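# Sharp persistence asymptotics for fractional Brownian motion and the Dieker–Yakir conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that fractional Brownian motion conditioned to stay below an arbitrary wall decorrelates across scales at a polynomial rate, for every Hurst index $H\in(0,1)$. Combined with re-rooting identities, this has three consequences. The persistence probability is $C_HT^{H-1}(1+O(T^{-c}))$ for all $H$; for $H>1/2$ even its order was unknown. The Dieker–Yakir conjecture on discrete Pickands constants holds for all $H\in(0,1)$, in every dimension. The discretisation error of the maximum has a limit law, and the tangent process at the maximum exists, for all $H$.

## 1. Results

Fix $H\in(0,1)$ and $d\ge1$. Let $B$ be the continuous centred Gaussian field on $\mathbb R^d$ with covariance
$$K(t,u)=\tfrac12\big(|t|^{2H}+|u|^{2H}-|t-u|^{2H}\big).$$
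Positive constants $c,C$ depend only on $H$ and $d$ and may change from line to line. We do not optimise exponents.

### Persistence

For $d=1$ let $p(T)=\mathbb P(\sup_{[0,T]}B\le1)$. Molchan [12] proved
$$p(T)=T^{H-1+o(1)}.\tag{1}$$
Aurzada [2] reduced the error to powers of $\log T$. For $H>1/2$ the best bounds known to us are those of Aurzada, Guillotin-Plantard and Pène [4]:
$$cT^{H-1}(\log T)^{-1/(2H)}\le p(T)\le CT^{H-1}.$$
For $H<1/2$, Mönch [13] recently proved $p(T)\sim C_HT^{H-1}$. His proof uses total positivity of the finite-dimensional laws, which fails for $H>1/2$.

**Theorem 1.** For every $H\in(0,1)$ there is $C_H\in(0,\infty)$ such that
$$p(T)=C_H\,T^{H-1}\big(1+O(T^{-c})\big),\qquad T\to\infty.$$

The asymptotic is new for $H>1/2$. The error term is new for every $H\ne1/2$.

### Pickands constants

For $\delta\ge0$, with the convention $0\mathbb Z^d=\mathbb R^d$, let
$$\mathcal H^\delta=\lim_{T\to\infty}T^{-d}\,\mathbb E\sup_{t\in[0,T]^d\cap\delta\mathbb Z^d}e^{\sqrt2B(t)-|t|^{2H}}\in(0,\infty).$$
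Dębicki, Hashorva and Michna [9] proved $\mathcal H^\delta\to\mathcal H^0$ for a general class of fields. For $d=1$, Dieker and Yakir [10, Conjecture 1] conjectured that $\delta^{-H}(\mathcal H^0-\mathcal H^\delta)$ has a finite positive limit.

Bisewski and Jasnovidov [5] proved the conjecture for $H=1/2$ and disproved it in the degenerate case $H=1$. They also proved the upper bounds $O(\delta^H)$ for $H<1/2$ and $O(\delta^H|\log\delta|^{1/2})$ for $H>1/2$, and gave a heuristic linking the limit to the behaviour of $B$ near its maximum.

**Theorem 2.** Let $H\in(0,1)$ and $d\ge1$. As $R\to\infty$, the field $B$ conditioned on $\{B(k)\le0:\ k\in\mathbb Z^d,\ |k|\le R\}$ converges in law, locally uniformly, to a field $Y$. The constant $\kappa=\mathbb E\sup_{\mathbb R^d}Y$ lies in $(0,\infty)$, and
$$\mathcal H^0-\mathcal H^\delta=\sqrt2\,\kappa\,\mathcal H^0\,\delta^H+O(\delta^{H+c}),\qquad\delta\downarrow0.$$

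This settles all remaining cases of the conjecture.

### The maximum on an interval

Let $d=1$, let $\tau$ be the a.s. unique maximiser of $B$ on $[0,1]$, and put
$$\Delta_n=n^H\Big(B(\tau)-\max_{0\le k\le n}B(k/n)\Big),\qquad \Xi_a(t)=a^H\big(B(\tau+t/a)-B(\tau)\big).$$
Asmussen, Glynn and Pitman [1] found the limit law of $\Delta_n$ for $H=1/2$. In the fractional case, Borovkov, Mishura, Novikov and Zhitlukhin [6] proved $\mathbb E\Delta_n=O(\sqrt{\log n})$. Mönch [13] proved that $\Xi_a$ converges for $H<1/2$.

**Theorem 3.** Let $H\in(0,1)$ and $d=1$.

(a) $\Delta_n$ converges to $\sup Y$ in the Wasserstein-1 distance at rate $O(n^{-c})$. In particular, $\mathbb E\Delta_n=\kappa+O(n^{-c})$.

(b) As $a\to\infty$, $\Xi_a$ converges in law, locally uniformly, to an $H$-self-similar process.

To our knowledge, (a) is new for $H\neq1/2$ and (b) is new for $H>1/2$. For $H=1/2$, [1] gives $\kappa=-\zeta(1/2)/\sqrt{2\pi}$, and Theorem 2 then recovers the limit $-\zeta(1/2)/\sqrt\pi$ found in [5].

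### Method

We start from the idea of [9]: shift invariance allows one to re-root the field, which turns a global comparison of suprema into a single local expectation. In each of our problems, this is an expectation for $B$ conditioned to stay below a wall. The new ingredient, Theorem 4 below, shows that such expectations barely depend on distant parts of the wall.

Its proof combines the Helffer–Sjöstrand method [11] with a Combes–Thomas weight [7] in the variable $\log|t|$. It uses convexity, and no positive correlation.

## 2. Decoupling of scales

A *wall event* is an event of positive probability of the form
$$W=\{B(t)\le b(t)\text{ for all }t\in S\},$$
where the set of *sites* $S\subset\mathbb R^d\setminus\{0\}$ is countable and $b:S\to\mathbb R$. Write $\mathbb P_W,\mathbb E_W$ for conditioning on $W$, and $\mu_W$ for the conditional law of $B$.

Lemma 5 will fix a number $\varepsilon=\varepsilon(H,d)$ with $0<\varepsilon<\min(H,1-H)$. Put $\omega(t)=(1+|t|)^{H+\varepsilon}$. Let $\mathcal X$ be the separable Banach space of continuous functions $x$ with $x(0)=0$ and $x/\omega\to0$ at infinity, with norm $\|x\|=\sup|x|/\omega$.

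By self-similarity, $\sum_{k\ge0}2^{-k(H+\varepsilon)}\sup_{|t|\le2^k}|B(t)|$ is in $L^2$. Hence $B\in\mathcal X$ a.s. and $\mathbb E\|B\|^2<\infty$. Let
$$\mathsf d(\mu,\mu')=\sup\Big\{\int f\,d\mu-\int f\,d\mu':\ f\text{ is 1-Lipschitz on }\mathcal X\Big\}.$$
This is a complete metric on the laws on $\mathcal X$ with finite first moment.

**Theorem 4.** Let $W$ and $G$ be wall events with $\mathbb P(W\cap G)>0$. Suppose all sites of $G$ satisfy $|t|\ge R$, where $R\ge1$. Then
$$\mathsf d(\mu_{W\cap G},\mu_W)\le CR^{-\varepsilon}\Big(\frac{\mathbb P(W)}{\mathbb P(W\cap G)}\Big)^{1/2}.$$

### 2.1 Two weighted inequalities

Let $F\subset\mathbb R^d\setminus\{0\}$ be finite. The representation
$$K(t,u)=c\int_{\mathbb R^d}(e^{i\lambda\cdot t}-1)(e^{-i\lambda\cdot u}-1)|\lambda|^{-2H-d}\,d\lambda\tag{2}$$
shows that the matrix $K=(K(t,u))_{t,u\in F}$ is positive definite. Put $A=K^{-1}$. The norms $|b|_K=\langle b,Kb\rangle^{1/2}$ and $|v|_A=\langle v,Av\rangle^{1/2}$ are dual to each other. In particular,
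$$|v_t|\le|t|^H|v|_A.\tag{3}$$

Fix a smooth $\psi_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Set
$$\rho_t=|t|^\varepsilon,\qquad\psi_t=\psi_0(\log(|t|/R)),$$
and regard $\rho$ and $\psi$ as diagonal matrices. Note that $\psi_t\le CR^{-\varepsilon}\rho_t$.

**Lemma 5.** If $\varepsilon=\varepsilon(H,d)>0$ is small enough, then for all $F$, all $R\geq 1$ and all $v\in\mathbb R^F$,
$$\langle\rho^2v,Av\rangle\ge\tfrac29|\rho v|_A^2,\qquad|\psi v|_A\le CR^{-\varepsilon}|\rho v|_A.$$

*Proof.* We diagonalise $K$ by the Mellin transform. Let $(\Theta_m)$ be a real orthonormal basis of spherical harmonics on $\mathbb S^{d-1}$, and let $k=k(m)$ be the degree of $\Theta_m$. Let $j_k(r)$ be $r^{1-d/2}J_{k+d/2-1}(r)$ minus its value at $r=0$, where $J$ is the Bessel function. Each $j_k$ is bounded and is $O(r)$ at $0$. For $d=1$ only $k=0,1$ occur, and $j_0,j_1$ are multiples of $\cos r-1$ and $\sin r$.

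The plane-wave expansion turns (2) into
$$K(t,u)=c\sum_m\Theta_m\big(\tfrac t{|t|}\big)\Theta_m\big(\tfrac u{|u|}\big)\int_0^\infty j_k(r|t|)\,j_k(r|u|)\,r^{-2H-1}dr.$$
Weber's integral, analytically continued when $k=0$, gives
$$\mathcal M_k(w):=\int_0^\infty r^{w-1}j_k(r)\,dr=2^{w-d/2}\frac{\Gamma((k+w)/2)}{\Gamma((k+d-w)/2)},\qquad-1<\operatorname{Re}w<0.$$
This function has no zeros or poles in the strip. By Stirling's formula and $|\Gamma(\bar z)|=|\Gamma(z)|$,
$$|\mathcal M_k(w)|\asymp(1+k+|\operatorname{Im}w|)^{\operatorname{Re}w-d/2},$$
uniformly in $k$ and $\operatorname{Im}w$, for $\operatorname{Re}w$ in compact subsets of $(-1,0)$.

Put $y_0=\frac12\min(H,1-H)$ and $e_{m,\xi}(t)=|t|^{H+i\xi}\Theta_m(t/|t|)$. For $|y|\le y_0$, apply Parseval's identity in $L^2(dr/r)$ to $r^{-H+y}j_k(r|t|)$ and $r^{-H-y}j_k(r|u|)$. This gives
$$\frac{|t|^y}{|u|^y}K(t,u)=\sum_m\int_{\mathbb R}\sigma_k(\xi+iy)\,e_{m,\xi}(t)\overline{e_{m,\xi}(u)}\,d\xi,\tag{4}$$
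where $\sigma_k(z)=c\,\mathcal M_k(-H-iz)\mathcal M_k(-H+iz)$. The function $\sigma_k$ is analytic, is positive on $\mathbb R$, and satisfies
$$|\sigma_k(\xi+iy)|\asymp(1+k+|\xi|)^{-2H-d},\qquad|y|\le y_0.\tag{5}$$
By (5) and Cauchy's estimate for $\sigma_k'$, we can fix $\varepsilon\in(0,y_0/2)$ such that
$$|\sigma_k(\xi+i\varepsilon)-\sigma_k(\xi)|\le\tfrac12\sigma_k(\xi)\quad\text{for all }k,\xi.$$

For $b\in\mathbb C^F$ write $\hat b_m(\xi)=\sum_tb_te_{m,\xi}(t)$, so that $|b|_K^2=\sum_m\int\sigma_k|\hat b_m|^2d\xi$. By (4) and Cauchy–Schwarz,
$$|\langle a,(\rho K\rho^{-1}-K)b\rangle|\le\tfrac12|a|_K|b|_K\quad\text{for all }a,b.$$
Given $v$, take $b=\rho Av$, so that $\rho v=\rho K\rho^{-1}b$. Then
$$\langle\rho^2v,Av\rangle=\langle\rho K\rho^{-1}b,b\rangle\ge\tfrac12|b|_K^2,$$
while $|\rho v|_A\le\frac32|b|_K$ by duality. This proves the first inequality.

Multiplying $b_t$ by $|t|^{i\eta}$ translates each $\hat b_m$ by $\eta$. By (5), this operation has norm at most $C(1+|\eta|)^{H+d/2}$ for $|\cdot|_K$. Now
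$$\psi_t/\rho_t=R^{-\varepsilon}q(\log|t|-\log R),$$
where $q(s)=e^{-\varepsilon s}\psi_0(s)$ is a Schwartz function. Fourier inversion of $q$ shows that $\psi\rho^{-1}$ has norm at most $CR^{-\varepsilon}$ for $|\cdot|_K$. By duality the same holds for $|\cdot|_A$. ∎

### 2.2 Proof of Theorem 4

**Step 1: a finite-dimensional statement.** Let $\mu$ be the probability measure on $\mathbb R^F$ with density proportional to $e^{-\Phi}$, where
$$\Phi(x)=\tfrac12\langle x,Ax\rangle+\sum_{t\in F}V_t(x_t)$$
and each $V_t$ is smooth, convex and nonnegative. Let $f$ be 1-Lipschitz for the norm $\max_t|x_t|/\omega(t)$. Let $g\in L^2(\mu)$ depend only on the coordinates with $|t|\ge R$. We claim that
$$|\operatorname{Cov}_\mu(f,g)|\le CR^{-\varepsilon}\|g\|_{L^2(\mu)}.\tag{6}$$
By density we may assume that $g$ is smooth and bounded.

For a smooth compactly supported vector field $v$, put $\nabla^*v=\langle\nabla\Phi,v\rangle-\operatorname{div}v$. This is the adjoint of $\nabla$ in $L^2(\mu)$. Two integrations by parts give
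$$\int\nabla^*v\,\nabla^*v'\,d\mu=\int\Big(\langle v,Av'\rangle+\sum_tV_t''v_tv'_t+\sum_{s,t}\partial_sv_t\,\partial_tv'_s\Big)d\mu.\tag{7}$$

The functions $\nabla^*\nabla\varphi$ with $\varphi\in C_c^\infty$ are dense among the centred functions in $L^2(\mu)$; we recall the argument from [8]. If $h$ is orthogonal to all of them, elliptic regularity shows that $h$ is smooth and $\nabla^*\nabla h=0$. Hence $\int|\nabla(\chi h)|^2d\mu=\int h^2|\nabla\chi|^2d\mu$ for all $\chi\in C_c^\infty$. Letting $\chi\uparrow1$ with $\sup|\nabla\chi|\to0$ shows that $h$ is constant.

So, given $\eta>0$, we can write
$$f-\int f\,d\mu=\nabla^*v+e,\qquad v=\nabla\varphi,\quad\varphi\in C_c^\infty,\quad\|e\|_{L^2(\mu)}\le\eta.$$

**Step 2: a weighted energy bound.** Define
$$Q=\int\Big(|\rho v|_A^2+\sum_t\rho_t^2V_t''v_t^2+\sum_{s,t}\rho_t^2(\partial_s\partial_t\varphi)^2\Big)d\mu.$$
By (7), Lemma 5 and $V_t''\ge0$,
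$$\tfrac29Q\le\int\nabla^*(\rho^2v)\,\nabla^*v\,d\mu=\int\langle\rho^2v,\nabla f\rangle\,d\mu-\int e\,\nabla^*(\rho^2v)\,d\mu.$$
By (3), $|\rho_t^2v_t|\le\omega(t)|\rho v|_A$, so the first term on the right is at most $Q^{1/2}$. By (7), $\|\nabla^*(\rho^2v)\|_{L^2(\mu)}\le C_FQ^{1/2}$, where $C_F$ may depend on $F$ but not on $\varphi$. Therefore
$$Q^{1/2}\le\tfrac92(1+C_F\eta).$$

**Step 3: proof of (6).** Since $\psi_t=1$ for $|t|\ge R$, we have $\langle v,\nabla g\rangle=\langle\psi v,\nabla g\rangle$. Hence
$$\operatorname{Cov}_\mu(f,g)=\int g\,\nabla^*(\psi v)\,d\mu+\int ge\,d\mu.$$
Using (7), Lemma 5, $\psi_s\psi_t\le\frac12(\psi_s^2+\psi_t^2)$ and $\psi_t\le CR^{-\varepsilon}\rho_t$, we get
$$\int(\nabla^*(\psi v))^2d\mu=\int\Big(|\psi v|_A^2+\sum_t\psi_t^2V_t''v_t^2+\sum_{s,t}\psi_s\psi_t(\partial_s\partial_t\varphi)^2\Big)d\mu\le CR^{-2\varepsilon}Q.$$
Apply Cauchy–Schwarz and let $\eta\to0$. This proves (6), with a constant independent of $F$ and of the $V_t$.

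**Step 4: passage to walls.** Let $f$ be 1-Lipschitz on $\mathcal X$. Let $F_n=2^{-n}\mathbb Z^d\cap[-n,n]^d\setminus\{0\}$, and let $\chi_s$, $s\in F_n$, be the multilinear tent functions of the grid $2^{-n}\mathbb Z^d$. Set
$$\pi_nx=\omega\sum_{s\in F_n}\chi_s\,x(s)/\omega(s).$$
Then $\|\pi_nx\|\le\max_{F_n}|x|/\omega$, and $\pi_nx\to x$ in $\mathcal X$.

Let $W_k,G_k$ be the events given by the first $k$ constraints of $W,G$. Let $F$ consist of their sites together with $F_n$. Fix a smooth convex $V\ge0$ vanishing exactly on $(-\infty,0]$. Apply (6) to $f\circ\pi_n$ and $g=\mathbf 1_{G_k}$, with $V_t=NV(\cdot-b(t))$ at the sites of $W_k$ and $V_t=0$ elsewhere.

Let $N\to\infty$, then $k\to\infty$, then $n\to\infty$. Dominated convergence gives
$$|\operatorname{Cov}_{\mathbb P_W}(f(B),\mathbf 1_G)|\le CR^{-\varepsilon}\,\mathbb P_W(G)^{1/2}.$$
Divide by $\mathbb P_W(G)$. ∎

### 2.3 Repulsion from the wall

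By (2), $\chi-\chi(0)$ belongs to the Cameron–Martin space $\mathbb H$ of $B$ for every $\chi\in C_c^\infty(\mathbb R^d)$. So we can fix $\phi\in\mathbb H$ with $0\le\phi\le1$ and $\phi=1$ on $\{|t|\ge1\}$. Shifting by such functions is a standard device in persistence problems; see [3].

**Lemma 6.** For every wall event $W$ and all $a,L>0$,
$$\mathbb P_W\big(B(t)>b(t)-a\text{ for some }t\in S,\ |t|\ge L\big)\le CaL^{-H}\sqrt{1+\log(1/\mathbb P(W))}.$$

*Proof.* Let $h=a\phi(\cdot/L)$. By self-similarity, $\sigma:=\|h\|_{\mathbb H}=aL^{-H}\|\phi\|_{\mathbb H}$. We may assume $\sigma\le1$. Let $\xi$ be the standard normal variable associated with $h/\sigma$. Jensen's inequality gives $e^{\lambda\mathbb E_W\xi}\le e^{\lambda^2/2}/\mathbb P(W)$ for all real $\lambda$, so $|\mathbb E_W\xi|\le\sqrt{2\log(1/\mathbb P(W))}$.

The event $\{B+h\le b\text{ on }S\}$ is contained in $W$ and is disjoint from the event in the lemma. By the Cameron–Martin formula, its $\mathbb P_W$-probability is
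$$\mathbb E_We^{\sigma\xi-\sigma^2/2}\ge1-\sigma|\mathbb E_W\xi|-\sigma^2/2.\qquad∎$$

Below we use, without further comment, the Borell–TIS inequality: the supremum of an a.s. bounded centred Gaussian process has Gaussian tails.

## 3. Proof of Theorem 1

Write $M[a,b]=\sup_{[a,b]}B$ and $m=\mathbb EM[0,1]>0$. Let $W_T=\{M[0,T]\le1\}$; this is a wall event with rational sites. Put
$$U(T)=Hm\,T^{H-1}/p(T).$$
By (1), $U(T)=T^{o(1)}$.

Take $T$ large and $T'\in[T,2T]$. All estimates below are uniform in $T'$. Call a quantity *negligible* if it is $O(T^{-k})$ for every $k$. By (1), it stays negligible after division by $p(T')$. Set
$$L=T^{\varepsilon/2},\qquad s=L^{-H/2},\qquad D_r=M[0,r]-M[s,r]\quad(r\ge1).$$

**Re-rooting at $s$.** Stationarity of increments gives $\mathbb EM[s,T']=\mathbb EM[0,T'-s]$. By self-similarity,
$$\mathbb ED_{T'}=m\big(T'^H-(T'-s)^H\big)=Hm\,s\,T'^{H-1}\big(1+O(1/T)\big).\tag{8}$$

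Let $\Omega=\{\sup_{[0,s]}|B|\le1\}$. Then $\mathbb P(\Omega^c)\le C\exp(-cs^{-2H})$ is negligible. Since $0\le D_r\le2\sup_{[0,s]}|B|$, Cauchy–Schwarz shows that $\mathbb E[D_r;\Omega^c]$ is negligible too, uniformly in $r$.

On $\Omega$, the inequality $D_{T'}>0$ forces $M[0,T']=M[0,s]\le1$. Hence
$$\mathbb ED_{T'}/p(T')=\mathbb E_{W_{T'}}D_{T'}+\text{negligible}.\tag{9}$$

**Localisation.** On $\Omega$, both $D_{T'}$ and $D_L$ lie in $[0,2]$. They are equal if also $M[L,T']\le-1$, because $B(s)\ge-1$. Lemma 6 with $a=2$ therefore gives
$$|\mathbb E_{W_{T'}}(D_{T'}-D_L)|\le CL^{-H}\sqrt{\log T}.\tag{10}$$

**Decoupling.** The functional $D_L$ is $CL$-Lipschitz on $\mathcal X$. By (1), $p(T)/p(T')=T^{o(1)}$. Theorem 4 with $R=T$ gives
$$|\mathbb E_{W_{T'}}D_L-\mathbb E_{W_T}D_L|\le L\,T^{-\varepsilon+o(1)}=L^{-1}T^{o(1)}.\tag{11}$$

Combining (8)–(11) and dividing by $s$, we obtain
$$U(T')=s^{-1}\mathbb E_{W_T}D_L+O(T^{-\varepsilon H/5}).$$
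The main term does not depend on $T'$. Thus $|U(T')-U(T)|\le CT^{-\varepsilon H/5}$ for all $T'\in[T,2T]$. Summing over dyadic scales shows that $U$ has a finite limit $U_\infty$, and that
$$U(T)=U_\infty+O(T^{-\varepsilon H/5}).$$
If $U_\infty$ were $0$, this would contradict $U(T)=T^{o(1)}$. The theorem follows with $C_H=Hm/U_\infty$. ∎

## 4. Proof of Theorem 2

Throughout, $\delta>0$ is small and $\theta=\sqrt2\,\delta^H$. Put
$$X(t)=B(t)-\tfrac\theta2|t|^{2H},\qquad Z=e^{\theta X},\qquad N=\sup_{\mathbb R^d}X\ge0.$$
Then $Z$ has the law of $t\mapsto\exp(\sqrt2B(\delta t)-|\delta t|^{2H})$. For $1\le R\le\infty$ let
$$W_{\theta,R}=\{B(k)\le\tfrac\theta2|k|^{2H}\text{ for all }k\in\mathbb Z^d,\ |k|\le R\}.$$
For finite $R$, define $W_{0,R}$ in the same way with $\theta=0$. In this section $W$ denotes $W_{\theta,\infty}$.

### 4.1 Re-rooting at the lattice maximum

We use three facts from [9, Section 2]; see also [10] for $d=1$. The first is that $\mathcal H^\delta\to\mathcal H^0$. The second is that, with $\Sigma=\sum_{k\in\mathbb Z^d}Z(k)$,
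$$\delta^d\mathcal H^\delta=\mathbb E\frac{\sup_{\mathbb Z^d}Z}{\Sigma},\qquad\delta^d\mathcal H^0=\mathbb E\frac{\sup_{\mathbb R^d}Z}{\Sigma}.\tag{12}$$
The third is that, for measurable $\Psi\ge0$ satisfying $\Psi(az)=\Psi(z)$ for all $a>0$,
$$\mathbb E[Z(j)\Psi(Z)]=\mathbb E\,\Psi(Z(\cdot-j)).\tag{13}$$

**Lemma 7.** We have $\mathbb P(W)=\delta^d\mathcal H^\delta$ and $\mathcal H^0/\mathcal H^\delta=\mathbb E_We^{\theta N}$.

The first identity is known; compare [10].

*Proof.* Let $J$ be the a.s. unique maximiser of $Z$ on $\mathbb Z^d$, so that $W=\{J=0\}$ a.s. Let $z^*$ denote the supremum of $z$ over either $\mathbb Z^d$ or $\mathbb R^d$. For $j\in\mathbb Z^d$, apply (13) to
$$\Psi(z)=\frac{z^*}{z(j)}\,\frac{z(0)}{\sum_kz(k)}\,\mathbf 1\{J(z)=j\}.$$
Since $Z(0)=1$, this gives
$$\mathbb E[Z^*/\Sigma;\,J=j]=\mathbb E[Z^*Z(-j)/\Sigma;\,W].$$
Summing over $j$ yields $\mathbb E[Z^*/\Sigma]=\mathbb E[Z^*;W]$. Now use (12). ∎

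In particular, $\mathbb P(W)\ge c\delta^d$.

### 4.2 The limit field

We first show that
$$cR^{-d}\le\mathbb P(W_{0,R})\le\mathbb P(W_{\theta,R})\le CR^{-d},\qquad1\le R\le1/\delta.\tag{14}$$
Since $\delta$ can be taken arbitrarily small, this gives $\mathbb P(W_{0,R})\asymp R^{-d}$ for all $R\ge1$.

For the upper bound, let $\Lambda=\{k\in\mathbb Z^d:|k|\le R/2\}$. By (13),
$$|\Lambda|\,\mathbb P(W_{\theta,R})\le\sum_{j\in\Lambda}\mathbb P(Z\le1\text{ on }\Lambda-j)=\mathbb E\max_\Lambda Z\le\mathbb E\sup_{|t|\le1}e^{\sqrt2B(t)}<\infty.$$

For the lower bound, consider the event that $B<0$ on $\{R\le|t|\le2R\}$. Its probability does not depend on $R$. It is positive, as a Cameron–Martin shift by a large multiple of $\phi$ shows. On this event, the lattice maximiser $j$ of $B$ over $\{|k|\le2R\}$ satisfies $|j|\le R$, so $B(j+k)\le B(j)$ for all $|k|\le R$. A union bound over $j$ gives $c\le CR^d\,\mathbb P(W_{0,R})$. This proves (14).

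By (14) and Theorem 4, $\mathsf d(\mu_{W_{0,R}},\mu_{W_{0,R'}})\le CR^{-\varepsilon}$ for $R\le R'\le2R$. Summing over dyadic scales, we obtain a law $\nu$ on $\mathcal X$ with
$$\mathsf d(\mu_{W_{0,R}},\nu)\le CR^{-\varepsilon}.\tag{15}$$
Let $Y$ have law $\nu$. This proves the first assertion of Theorem 2.

The same argument applies to $W_{\theta,R}$ up to radius $1/\delta$. Since $\mathbb P(W)\ge c\delta^d$, one further application of Theorem 4 passes from radius $1/\delta$ to $\infty$. Thus
$$\mathsf d(\mu_{W_{\theta,R}},\mu_W)\le CR^{-\varepsilon},\qquad1\le R\le1/\delta.$$

Next we remove the drift. We have
$$q:=\mathbb P(W_{\theta,R}\setminus W_{0,R})\le\sum_{0<|k|\le R}\mathbb P\big(0<B(k)\le\tfrac\theta2|k|^{2H}\big)\le C\theta R^{d+1}.$$
If $f$ is 1-Lipschitz with $f(0)=0$, then $|f(B)|\le\|B\|$, and
$$|\mathbb E_{W_{\theta,R}}f(B)-\mathbb E_{W_{0,R}}f(B)|\le\frac{(q\,\mathbb E\|B\|^2)^{1/2}}{\mathbb P(W_{0,R})}+\frac{q\,\mathbb E\|B\|}{\mathbb P(W_{0,R})^2}\le C\theta^{1/2}R^{3d}.$$
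Choose $R=\delta^{-H/(12d)}$. With $\beta=\varepsilon H/(12d)$, these bounds and (15) give
$$\mathsf d(\mu_W,\nu)\le C\delta^\beta.\tag{16}$$

### 4.3 Localising the supremum

Let $\ell=\log(1/\delta)$. Let $[t]\in\mathbb Z^d$ be obtained by rounding each coordinate of $t$ towards zero. Since $|[t]|\le|t|$, we have $X(t)-X([t])\le B(t)-B([t])$.

For $x\ge\ell$, let $\Omega_x$ be the event that

- $B(t)-B([t])\le x$ for all $|t|\le e^{2x}$, and
- $X(t)\le0$ for all $|t|\ge e^{2x}$.

The first condition fails with probability at most $Ce^{2dx-cx^2}$. For the second, note that $\sup_{|t|\ge r}B(t)/|t|^{2H}$ has the law of $r^{-H}\sup_{|t|\ge1}B(t)/|t|^{2H}$, and the last process is a.s. bounded because $B\in\mathcal X$. So the second condition fails with probability at most
$$C\exp\big(-c(\delta e^{2x})^{2H}\big)\le C\exp(-ce^{2Hx}).$$
We have $N\le x$ on $W\cap\Omega_x$, and $\mathbb P(W)\ge ce^{-dx}$. Therefore
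$$\mathbb P_W(N>x)\le\mathbb P_W(\Omega_x^c)\le Ce^{-cx^2},\qquad x\ge\ell.\tag{17}$$

Put $\kappa_\delta=\theta^{-1}(\mathcal H^0/\mathcal H^\delta-1)$. By Lemma 7 and (17),
$$|\kappa_\delta-\mathbb E_WN|\le\theta\,\mathbb E_W[N^2e^{\theta N}]\le C\theta\ell^2.$$

For $L\ge2\sqrt d$ let $f_L(x)=\sup_{|t|\le L}x(t)$. This is a nonnegative $CL$-Lipschitz function on $\mathcal X$. By Lemma 6, outside an event of $\mathbb P_W$-probability at most $C\ell^2L^{-H}$, we have $X(k)\le-\ell$ at every lattice point with $|k|\ge L/2$. If $\Omega_\ell$ also occurs, then $X(t)\le0$ for all $|t|\ge L$, so $N=f_L(X)$. Together with (17), this gives
$$0\le\mathbb E_W[N-f_L(X)]\le C\ell^3L^{-H}+Ce^{-c\ell^2}.$$
Also $|f_L(X)-f_L(B)|\le\theta L^2$. Using (16), we conclude that
$$|\kappa_\delta-\mathbb Ef_L(Y)|\le C\big(\ell^3L^{-H}+L^2\delta^\beta\big).\tag{18}$$

Given a large $L$, take $\delta=L^{-3/\beta}$ and apply (18) with radii $L$ and $2L$. This gives $\mathbb E[f_{2L}(Y)-f_L(Y)]\le CL^{-H/2}$. By dyadic summation and monotone convergence, $\kappa=\mathbb E\sup Y$ is finite and
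$$\mathbb E[\sup Y-f_L(Y)]\le CL^{-H/2}.\tag{19}$$
Now (18) with $L=\delta^{-\beta/3}$ gives $\kappa_\delta=\kappa+O(\delta^c)$. That is,
$$\mathcal H^0/\mathcal H^\delta=1+\sqrt2\,\kappa\,\delta^H+O(\delta^{H+c}),$$
which yields the stated expansion.

### 4.4 Positivity of $\kappa$

Take $h\in C_c^\infty((0,1)^d)$ with $\|h\|_{\mathbb H}=1$ and $h(t_0)>0$ for some $t_0$. Let $\xi$ be the associated standard normal variable. It is independent of $B-\xi h$. Since $h$ vanishes on $\mathbb Z^d$, the event $W_{0,R}$ depends only on $B-\xi h$. By Jensen's inequality,
$$\mathbb E_{W_{0,R}}[B(t_0)^+]\ge\mathbb E\big(\xi h(t_0)+\mathbb E_{W_{0,R}}B(t_0)\big)^+.$$
Letting $R\to\infty$ and using (15), we get
$$\kappa\ge\mathbb E[Y(t_0)^+]\ge\mathbb E\big(\xi h(t_0)+\mathbb EY(t_0)\big)^+>0.\qquad∎$$

## 5. Proof of Theorem 3

Let $n$ be large, not necessarily an integer. Put $\ell=\log n$ and $\gamma=\varepsilon/4$. *Negligible* now means $O(n^{-k})$ for every $k$.

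Let $\tau_n$ maximise $B$ on $[0,n]$, and let $J$ maximise $B$ on $I=\{0,\dots,\lfloor n\rfloor\}$. Set $\widetilde B=B(J+\cdot)-B(J)$. The oscillation
$$O_n=\sup\{|B(t)-B(u)|:\ t,u\in[-n,2n],\ |t-u|\le1\}$$
satisfies $\mathbb P(O_n>x)\le Cne^{-cx^2}$. So $\mathbb P(O_n>\ell)$ and $\mathbb E(O_n-\ell)^+$ are negligible.

For $j\in I$ put
$$W^j=\{B\le0\text{ on }I-j\},\qquad p_j=\mathbb P(W^j),\qquad R_j=\min(j,\lfloor n\rfloor-j).$$
Re-rooting at $j$ shows that $p_j=\mathbb P(J=j)$ and that, given $J=j$, the process $\widetilde B$ has law $\mu_{W^j}$.

**The grid maximiser is far from the endpoints.** If $J<\sqrt n$, then outside a negligible event
$$M[0,n]\le M[0,\sqrt n]+O_n\le n^{2H/3}.$$
By scaling, $\mathbb P(M[0,n]\le n^{2H/3})=p(n^{1/3})$. By time reversal, $\lfloor n\rfloor-J$ has the same law as $J$. Since $\gamma<(1-H)/3$, (1) gives
$$\mathbb P(R_J<\sqrt n)\le Cn^{-\gamma}.\tag{20}$$

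**The re-rooted process is close to $Y$.** For $R_j\geq1$, Theorem 4, (14) and (15) give
$$\mathsf d(\mu_{W^j},\nu)\le CR_j^{-\varepsilon}\big(1+(R_jp_j)^{-1/2}\big).$$
By Cauchy–Schwarz and $\sum p_j=1$,
$$\sum_{j:R_j\ge\sqrt n}p_j\,\mathsf d(\mu_{W^j},\nu)\le Cn^{-\varepsilon/2}+C\Big(\sum_{j:R_j\ge\sqrt n}R_j^{-1-2\varepsilon}\Big)^{1/2}\le Cn^{-\varepsilon/2}.$$
With (20), this shows that for bounded Lipschitz $f$ on $\mathcal X$,
$$|\mathbb Ef(\widetilde B)-\mathbb Ef(Y)|\le Cn^{-\gamma}\big(\operatorname{Lip}f+\sup|f|\big).\tag{21}$$

**The two maximisers are close.** Let $2\le L\le\sqrt n$. The indices with $p_j<n^{-2}$ have total probability at most $2/n$. For the others, apply Lemma 6 to $W^j$ with $a=2\ell$. Outside an event of probability $C\ell^2L^{-H}$, we obtain $B(k)\le B(J)-2\ell$ for all $k\in I$ with $|k-J|\ge L/2$. If also $O_n\le\ell$, then $B(t)<B(J)$ for all $t\in[0,n]$ with $|t-J|\ge L$. Hence
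$$\mathbb P(|\tau_n-J|\ge L)\le C\ell^2L^{-H}.\tag{22}$$

**Proof of (a).** Let $n$ be an integer and $L=n^{\gamma/2}$. By scaling, $\Delta_n$ has the law of $B(\tau_n)-B(J)$, which lies in $[0,O_n]$. By (20) and (22), this variable equals $f_L(\widetilde B)\wedge\ell$ outside an event of probability $O(n^{-c})$. So (21) gives, uniformly over 1-Lipschitz $g:\mathbb R\to\mathbb R$ with $g(0)=0$,
$$\mathbb Eg(\Delta_n)=\mathbb Eg(f_L(Y)\wedge\ell)+O(n^{-c}).$$
On $W_{0,n}$ we have $f_L(B)\le O_n$. Hence (14) and (15) give
$$\mathbb E(f_L(Y)-\ell)^+\le Cn\,\mathbb E(O_n-\ell)^++CLn^{-\varepsilon}=O(n^{-c}).$$
Together with (19), this yields $\mathbb Eg(\Delta_n)=\mathbb Eg(\sup Y)+O(n^{-c})$.

**Proof of (b).** Fix $r\ge1$; implied constants may now depend on $r$. For large $a$ and $a'\in[a,2a]$, put
$$\lambda=a^{\gamma/2},\qquad L=\lambda^{H/2},\qquad n=a'\lambda.$$
By scaling, $\Xi_{a'}$ has the law of $\lambda^{-H}(B(\tau_n+\lambda\,\cdot)-B(\tau_n))$. If $|\tau_n-J|<L$ and $O_n\le\ell$, this process differs from $\lambda^{-H}\widetilde B(\lambda\,\cdot)$ on $[-r,r]$ by at most $2(L+1)\ell\lambda^{-H}=O(a^{-c})$.

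Let $\Psi:C[-r,r]\to[-1,1]$ be 1-Lipschitz. The map $x\mapsto\Psi(\lambda^{-H}x(\lambda\,\cdot))$ is $O(\lambda^\varepsilon)$-Lipschitz on $\mathcal X$. By (21) and (22),
$$\mathbb E\Psi(\Xi_{a'})=\mathbb E\Psi\big(\lambda^{-H}Y(\lambda\,\cdot)\big)+O(a^{-c}),$$
uniformly in $\Psi$ and $a'$. The main term does not depend on $a'$. By dyadic summation, the laws of $\Xi_a$ on $C[-r,r]$ are Cauchy in the bounded-Lipschitz metric, and therefore converge.

Since $r$ is arbitrary, $\Xi_a$ converges in law locally uniformly. The limit is $H$-self-similar because $\Xi_{ab}=b^H\Xi_a(\cdot/b)$. ∎
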